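\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Bb}{\mathbb{B}}
\newcommand{\Le}{\mathcal{L}^d}
\newcommand{\Err}{\mathcal{E}}
\newcommand{\Rem}{\mathcal{R}}
\newcommand{\de}{\,\mathrm{d}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\tr}{tr}
\newcommand{\step}[2]{\par\medskip\noindent\underline{Step #1} #2\par\smallskip\noindent}
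\newcommand{\schema}[2]{\par\medskip\noindent\fbox{\begin{minipage}{.97\textwidth}
\smallskip\begin{center}\textsc{#1}\end{center}\smallskip #2\smallskip\end{minipage}}\par\medskip}

\begin{document}

\title[The $\theta$-method for Sobolev and $BV$ velocity fields]{Error estimates for the $\theta$-method:\\ the optimal rate for Sobolev velocity fields\\ and a logarithmic rate in $BV$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ciampa, Cortopassi, Crippa, D'Ambrosio and Spirito proved that the $\theta$-method with step $h$ approximates the flow of a bounded divergence-free field in $L^1_tW^{1,p}_x$, $1<p<\infty$, with an $L^1$ error $O(|\log h|^{-1})$. They left open the rate for $p=1$. We show that for $1<p<\infty$ the error is $O(|\log h|^{-p})$, and that this is optimal in every dimension $d\ge2$. For $p=1$, and more generally for fields in $L^1_tBV_x$, we prove the bound $O(|\log h|^{-1/18})$, with a constant that depends on the field only through its norms. This follows from a logarithmic stability estimate for the continuity equation with $BV$ fields, where the known bound involved a tower of exponentials. The same estimate shows that, in Bressan's mixing problem, an incompressible flow of cost $A\geq1$ cannot mix below the scale $\exp(-CA^{18})$.
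\end{abstract}

\maketitle

\section{Introduction}

This paper is about the speed at which a time discretization converges to the flow of a velocity field that is not Lipschitz. We determine the optimal rate for the $\theta$-method when the field has spatial regularity $W^{1,p}$ with $1<p<\infty$. We also show that a logarithmic rate persists for $W^{1,1}$ and for $BV$. These are the classes in which DiPerna and Lions \cite{DPL} and Ambrosio \cite{Am} constructed a unique flow. The last one allows jumps of the velocity, such as those across a vortex sheet.

\subsection{The $\theta$-method for a nonsmooth velocity field}
Let $d\ge2$, let $b:(0,T)\times\R^d\to\R^d$ be bounded and divergence-free, and consider
\begin{equation}\label{eq:ode}\tag{ODE}
\partial_tX(t,x)=b(t,X(t,x)),\qquad X(0,x)=x .
\end{equation}
The $\theta$-method, with $\theta\in[0,1]$, interpolates between the explicit and the implicit Euler schemes. Ciampa, Cortopassi, Crippa, D'Ambrosio and Spirito \cite{CCCDS} apply it with time step $h$ to a regularization of $b$. For $b\in L^1_tW^{1,p}_x$ with $1<p<\infty$, they prove that the error in $L^1$ on bounded sets is $O(|\log h|^{-1})$ \cite[Theorem 1]{CCCDS}. They examine optimality through numerical experiments, and they point out that their argument gives no explicit rate for $p=1$.

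\subsection{The optimal rate for Sobolev velocity fields}
The true rate depends on $p$.

\schema{Optimal error estimate for $1<p<\infty$}{If $b\in L^1_tW^{1,p}_x$, the error is $O(|\log h|^{-p})$, uniformly for fields with bounded norms. No scheme that uses only the time averages of $b$ over the steps, or its values at the grid times, has a better uniform rate. For each fixed $b$ the error is $o(|\log h|^{-p})$, and this cannot be improved either.}

These statements are Theorems \ref{t:sob} and \ref{t:opt}. When $b$ is regularized by convolution at scale $\e$, we also relax the coupling $\e=\sqrt h$ of \cite{CCCDS}: the scheme converges as soon as $\e\to0$ and $h/\e\to0$.

\subsection{Velocity fields with bounded variation}
The main part of the paper concerns the endpoint.

\schema{Error estimate for $p=1$ and for $BV$}{If $b\in L^1_tBV_x$, the error is $O(|\log h|^{-1/18})$. The constant depends on $b$ only through its supremum norm and the time integral of its total variation.}

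This is Theorem \ref{t:bv}. It follows from a stability estimate for the continuity equation (Theorem~\ref{t:stab}), which also gives a lower bound in Bressan's mixing problem \cite{Br} (Corollary \ref{c:mix}). We do not claim that $1/18$ is the best exponent. The optimal rate at the endpoint remains open; see Remark \ref{r:open}.

\subsection{Comparison with the literature}
For $p>1$, our upper bound uses the maximal function method of Crippa and De Lellis \cite{CDL}, as does \cite{CCCDS}. For the explicit Euler scheme, Cortopassi \cite{Co} proved the rate $|\log h|^{-1}$ in $L^p$. He bounds the logarithm of the error in $L^p$, so for $\theta=0$ the exponent $p$ is implicit in his argument. The same exponent appears in the sharp regularity estimates of Bru\`e and Nguyen \cite{BN}; see also the examples in \cite{ACM}. The main novelty for $p>1$ is therefore the lower bound for the scheme, together with the weaker coupling. The lower bound uses a multiscale variant of Pierrehumbert's random shears \cite{Pi}, and a negative moment of the distance between two particles, as in \cite{BCG}.

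For $W^{1,1}$ fields, the estimates of Bouchut and Crippa \cite{BC} depend on the equi-integrability of $\nabla b$. To our knowledge, the only earlier explicit estimate for general fields in terms of the total variation is due to Huysmans and Said \cite{HS}, who quantify Ambrosio's proof by a pigeonhole argument over scales. To reach accuracy $\lambda$, they need a perturbation whose reciprocal is a tower of exponentials of height $\exp(C/\lambda)$. Theorem \ref{t:stab} replaces this tower by $\exp(C\lambda^{-18})$. In the opposite direction, Bou-Rabee and Cooperman \cite{BRC} have recently disproved Bressan's conjecture by mixing to scale $e^{-A\log A}$ at cost $O(A)$.

The proof of Theorem \ref{t:stab} borrows several tools. Anisotropic kernels go back to Bouchut \cite{Bo} and Ambrosio \cite{Am}. The Gaussian commutator identity is due to Ambrosio and Trevisan \cite{AT}, and was combined with square functions in \cite{BCDJ}. The ellipticity of the curl-free condition away from rank-one matrices is the mechanism in De Philippis and Rindler's proof \cite{DR} of Alberti's rank-one theorem. The new ingredient is Lemma \ref{l:struct}, a weak approximation of $\nabla b/|\nabla b|$ by a matrix field whose variation \emph{along trajectories} is polynomial in the accuracy. Its proof is an energy decrement argument, modelled on the weak regularity lemma of Frieze and Kannan \cite{FK} in the form given in \cite{TTV}.

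\subsection{Notation}
We write $\Le$ for the Lebesgue measure, $|E|=\Le(E)$, and $B_r$ for the ball of radius $r$ about the origin. Matrices carry the Frobenius product $M:M'$ and norm $|M|$. We set $\sym M=(M+M^T)/2$ and $(\nabla b)_{ij}=\partial_jb_i$. Gradients and convolutions act in space only. For $BV$ fields, $\|\nabla b\|_{L^1_tL^1_x}$ means the time integral of the total variation. We use the weak norm
\[
\|\rho\|_*=\sup\Big\{\int\rho f\de x:\ |f|\le1,\ \Lip f\le1\Big\}.
\]

\section{The numerical scheme and main results}

Let $b$ be bounded and divergence-free, and assume that it belongs to $L^1((0,T);W^{1,p}(\R^d))$ or to $L^1((0,T);BV(\R^d))$. By \cite{DPL,Am} there is a map $X$, unique up to a null set of initial points, such that $X(\cdot,x)$ is an absolutely continuous solution of \eqref{eq:ode} for a.e.\ $x$ and each $X(t,\cdot)$ preserves $\Le$. It is called the \emph{regular Lagrangian flow} of $b$.

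Let $h=T/N$ and $t_i=ih$. We regularize $b$ in one of two ways. The first is the setting of \cite{CCCDS}.
\begin{itemize}
\item[(R1)] For some positive constants $\bar C,\alpha,\beta$, the fields $b_\e$ satisfy
\[
\|b_\e-b\|_{L^1_tL^1_x}\le\bar C\e^\alpha,\qquad \|\nabla b_\e\|_{L^\infty}\le\bar C\e^{-\beta},\qquad \|b_\e\|_{L^\infty}+\|\dive b_\e\|_{L^\infty}\le\bar C .
\]
We take $\e=h^{1/(2\beta)}$, with $h$ small in terms of $\bar C,\alpha,\beta$.
\item[(R2)] We take $b_\e=b*\varphi_\e$, where $\varphi$ is a standard mollifier supported in $B_1$. Here $\e$ is any number with $C_0h\le\e\le1/2$, where $C_0=1+8\|b\|_{L^\infty}\|\nabla\varphi\|_{L^1}$.
\end{itemize}

\schema{The scheme}{Let $\theta\in[0,1]$ and $v_i(x)=\int_{t_i}^{t_{i+1}}b_\e(s,x)\de s$. Starting from $X_0(x)=x$, solve
\begin{equation}\label{eq:scheme}
X_{i+1}=X_i+(1-\theta)v_i(X_i)+\theta v_i(X_{i+1}),\qquad i=0,\dots,N-1 .
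\end{equation}
The numerical flow $\tilde X$ is the piecewise affine interpolation in time of the maps $X_i$.}

In both settings $h\|\nabla b_\e\|_{L^\infty}\le1/8$, so \eqref{eq:scheme} has a unique solution by the contraction principle. We fix a ball $\Omega\subset\R^d$ and measure the error by
\[
\Err=\sup_{t\in[0,T]}\int_\Omega|\tilde X(t,x)-X(t,x)|\de x .
\]
In Theorems \ref{t:sob} and \ref{t:bv} and in Section \ref{s:rate}, constants depend only on $d$, $p$, $T$, $\Omega$, $\|b\|_{L^\infty}$, $\|\nabla b\|_{L^1_tL^p_x}$, and on $\bar C,\alpha,\beta$ or $\varphi$. For $BV$ fields we set $p=1$.

\begin{mainthm}[Sobolev velocity fields]\label{t:sob}
Let $1<p<\infty$ and let $b\in L^1((0,T);W^{1,p}(\R^d))$ be bounded and divergence-free. Then, for all $\theta\in[0,1]$,
\[
\Err\le\frac{C}{|\log h|^p}\quad\text{under {\rm(R1)}},\qquad\quad
\Err\le\frac{C}{|\log\e|^p}+C\Big(\frac h\e\Big)^p\quad\text{under {\rm(R2)}}.
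\]
Moreover, under {\rm(R1)}, $|\log h|^p\,\Err\to0$ as $h\to0$ for each fixed $b$.
\end{mainthm}

\begin{mainthm}[Optimality]\label{t:opt}
Let $d\ge2$, $1\le p<\infty$, $T=1$ and $\Omega=B_1$. There are $c,C>0$, depending only on $d$ and $p$, with the following properties.
\begin{itemize}
\item[(i)] For every sufficiently small $h=1/N$ there are divergence-free fields $b^0,b^1\in C_c^\infty((0,1)\times B_1)$ with $\|b^\sigma\|_{L^\infty}+\|\nabla b^\sigma\|_{L^\infty_tL^p_x}\le C$ for $\sigma=0,1$, such that
\[
b^0(t_i,\cdot)=b^1(t_i,\cdot),\qquad\int_{t_i}^{t_{i+1}}b^0(s,\cdot)\de s=\int_{t_i}^{t_{i+1}}b^1(s,\cdot)\de s\qquad\text{for all }i,
\]
and whose flows satisfy $\int_{B_1}|X^0(1,x)-X^1(1,x)|\de x\ge2c|\log h|^{-p}$. In particular, under {\rm(R2)}, for any $\theta$ and $\e$ one of the two fields has $\Err\ge c|\log h|^{-p}$.
\item[(ii)] Fix $\theta$, $\varphi$, and positive functions $\eta(h)\to0$ and $\e(h)\to0$ with $h/\e(h)\to0$. There is a bounded divergence-free $b\in L^\infty((0,1);W^{1,p}(\R^d))$, vanishing outside $B_1$, for which the error under {\rm(R2)} satisfies
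\[
\limsup_{h\to0}\frac{|\log h|^p\,\Err}{\eta(h)}=\infty .
\]
\end{itemize}
\end{mainthm}

For these fields, (R2) with $\e=\sqrt h$ is a special case of (R1). So the lower bounds also apply in the setting of \cite{CCCDS}.

\begin{mainthm}[$BV$ velocity fields]\label{t:bv}
Let $b\in L^1((0,T);BV(\R^d))$ be bounded and divergence-free. Then, for all $\theta\in[0,1]$,
\[
\Err\le\frac{C}{|\log h|^{1/18}}\quad\text{under {\rm(R1)}},\qquad\quad
\Err\le\frac{C}{|\log\e|^{1/18}}+C\,\frac h\e\quad\text{under {\rm(R2)}}.
\]
\end{mainthm}

The analytical result behind Theorem \ref{t:bv} is the following.

\begin{mainthm}[Logarithmic stability in $BV$]\label{t:stab}
Let $b\in L^1((0,T);BV(\R^d))$ be bounded and divergence-free, and let $F$ be a bounded vector field on $(0,T)\times\R^d$. Let $\rho:[0,T]\to L^\infty(\R^d)$ be a weakly-$*$ continuous distributional solution of
\[
\partial_t\rho+\dive(b\rho)=\dive F,\qquad|\rho|\le1 .
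\]
Assume that, for some $A>0$ and $0<\delta\le1/2$,
\[
\|\nabla b\|_{L^1_tL^1_x}\le A,\qquad\sup_t\|\rho(t)\|_{L^1}\le A,\qquad\|\rho(0)\|_*+\|F\|_{L^1_tL^1_x}\le\delta A .
\]
Then
\[
\sup_{t\in[0,T]}\|\rho(t)\|_*\le\frac{C_d\,A}{|\log\delta|^{1/18}},
\]
where $C_d$ depends only on $d$. The same holds on the torus $\T^d=\R^d/\mathbb Z^d$.
\end{mainthm}

\begin{cor}[Mixing]\label{c:mix}
Let $X$ be the flow of a smooth divergence-free field $b$ on $[0,T]\times\T^d$, let $A=1+\|\nabla b\|_{L^1_tL^1_x}$, and let $S=\{0\le x_2<1/2\}$. Suppose that $X(T,S)$ fills a proportion between $\kappa$ and $1-\kappa$ of every ball of radius $r$, where $\kappa>0$ and $0<r\le1/4$. Then
\[
r\ge\exp\big(-C(A/\kappa)^{18}\big),
\]
where $C$ depends only on $d$.
\end{cor}

\begin{rem}[What remains open]\label{r:open}
By Theorem \ref{t:opt}, the exponent in Theorem \ref{t:bv} cannot exceed $1$. By \cite[Theorem 1.2]{BRC}, Corollary \ref{c:mix} is false with $18$ replaced by $1$, and hence Theorem \ref{t:stab} is false with exponent $1$. We do not know the best exponents. We also do not prove that the terms in $h/\e$ are necessary.
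\end{rem}

\begin{rem}[The transport equation]
In \cite{CCCDS}, the solution $u(t)=u_0\circ X(t,\cdot)^{-1}$ of the transport equation is approximated by composing $u_0$ with the numerical flow of the field $-b(t-s,x)\mathbf 1_{\{s<t\}}$. The bounds of Theorems \ref{t:sob} and \ref{t:bv} apply to this field uniformly in $t$. So, for Lipschitz $u_0$ with compact support, that approximation converges in $L^\infty_tL^1_x$ at the same rates.
\end{rem}

\section{Error estimates for the flow}\label{s:rate}

In this section we prove Theorem \ref{t:sob} and deduce Theorem \ref{t:bv} from Theorem \ref{t:stab}. Both proofs use the scheme only through the following notion.

\begin{defn}
Let $E\subset\Omega$ be measurable. A measurable map $Y:[0,T]\times E\to\R^d$ is a \emph{$(\Lambda,\delta)$-flow of $b$} if $Y(0,x)=x$, each curve $Y(\cdot,x)$ is $\Lambda$-Lipschitz, $Y(t,\cdot)_\#(\mathbf 1_E\Le)\le\Lambda\Le$ for all $t$, and
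\[
\int_E\int_0^T|\partial_tY-b(t,Y)|\de t\de x\le\Lambda\delta .
\]
\end{defn}

\begin{lem}\label{l:scheme}
Under the hypotheses of Theorem \ref{t:sob} or Theorem \ref{t:bv}, there are a set $E\subset\Omega$ and a $(C,\delta)$-flow $Y$ of $b$ on $E$ such that
\begin{equation}\label{eq:reduce}
\Err\le\sup_t\int_E|Y(t,x)-X(t,x)|\de x+Ch+C|\Omega\setminus E| .
\end{equation}
Under {\rm(R1)}, $E=\Omega$ and $\delta=h^{\min\{1/2,\,\alpha/(2\beta)\}}$. Under {\rm(R2)}, $|\Omega\setminus E|\le C(h/\e)^p$ and $\delta=\e$.
\end{lem}

\begin{proof}
Put $\kappa=h\|\nabla b_\e\|_{L^\infty}\le1/8$.

\step{1}{Interpolation.}
We have $X_{i+1}=S_i\circ X_i$, where $S_i=(\id-\theta v_i)^{-1}\circ(\id+(1-\theta)v_i)$ is a bi-Lipschitz homeomorphism of $\R^d$ with $\Lip S_i\le2$. For $t\in[t_i,t_{i+1}]$ define
\begin{equation}\label{eq:Y}
Y(t,\cdot)=X_i+\int_{t_i}^t\big[(1-\theta)b_\e(s,X_i)+\theta b_\e(s,X_{i+1})\big]\de s .
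\end{equation}
Then $Y(t_i,\cdot)=X_i$ for all $i$, $|\partial_tY|\le C$ and $|Y-\tilde X|\le Ch$. Since also $|\tilde X-X|\le C$, \eqref{eq:reduce} holds for every $E\subset\Omega$.

Any convex combination $Z$ of the maps $X_i$, $X_{i+1}$, $Y(t,\cdot)$ has the form $(\id+y)\circ X_i$ with $\Lip y\le2\kappa\le1/4$. Therefore, for every measurable set $E'$,
\begin{equation}\label{eq:push}
\det\nabla X_i\ge c\ \text{ a.e.\ on }E'\quad\Longrightarrow\quad Z_\#(\mathbf 1_{E'}\Le)\le(4/3)^dc^{-1}\Le .
\end{equation}

\step{2}{Compression.}
Let $m_j=|\nabla v_j(X_j)|+|\nabla v_j(X_{j+1})|\le2\kappa$ and $q_i=\sum_{j<i}m_j^2$. For a matrix $H$ with $|H|\le1/2$ we have $|\log\det(I+H)-\tr H|\le C|H|^2$. The chain rule then gives
\[
\log\det\nabla X_i\ge-T\|\dive b_\e\|_{L^\infty}-Cq_i\qquad\text{a.e.}
\]
Under (R1) we have $\kappa\le\bar C\sqrt h$, so $q_N\le4\bar C^2T$, and we take $E=\Omega$. This is the Jacobian bound of \cite[Lemma 3.2]{CCCDS}.

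Under (R2) we use a stopping time. Set $E_i=\{q_i\le1\}$ and $E=\Omega\cap E_N$. By \eqref{eq:push},
\[
\|\mathbf 1_{E_j}m_j\|_{L^p}\le C\int_{t_j}^{t_{j+1}}\|\nabla b_\e(s)\|_{L^p}\de s .
\]
Suppose that $x\notin E_N$, and let $i$ be the last index with $x\in E_i$. Then
\[
1<q_{i+1}(x)\le2\kappa\sum_{j<N}\mathbf 1_{E_j}(x)\,m_j(x).
\]
Chebyshev's and Minkowski's inequalities give $|\Omega\setminus E|\le C\kappa^p\le C(h/\e)^p$.

In both settings, \eqref{eq:push} now applies on $E$ for every $i$. In particular $Y(t,\cdot)_\#(\mathbf 1_E\Le)\le C\Le$.

\step{3}{Consistency.}
For $t\in(t_i,t_{i+1})$,
\[
|\partial_tY-b(t,Y)|\le|b_\e(t,X_i)-b_\e(t,Y)|+|b_\e(t,X_{i+1})-b_\e(t,Y)|+|b_\e-b|(t,Y).
\]
Under (R1), the first two terms are at most $C\kappa\le C\sqrt h$, and the integral of the third over $(0,T)\times E$ is at most $C\e^\alpha$.

Under (R2), write the first two differences as integrals of $\nabla b_\e$ along segments of length at most $Ch$. By \eqref{eq:push} and H\"older's inequality, their integrals over $E$ are at most $Ch\|\nabla b_\e(t)\|_{L^p}$. The integral of the third term over $E$ is at most $C\|b_\e(t)-b(t)\|_{L^p}\le C\e\|\nabla b(t)\|_{L^p}$. We integrate in time and use $h\le\e$.
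\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sob}]
Let $\mathcal M$ be the Hardy--Littlewood maximal operator in space, and let $g$ be a large dimensional multiple of $\mathcal M|\nabla b|$. It is classical (see \cite[Appendix A]{CDL}) that $\|g\|_{L^1_tL^p_x}\le C\|\nabla b\|_{L^1_tL^p_x}$, and that for a.e.\ $t$ and all $x,y$ outside a null set
\[
|b(t,x)-b(t,y)|\le\big(g(t,x)+g(t,y)\big)|x-y| .
\]
Take $Y$, $E$, $\delta$ from Lemma \ref{l:scheme} and put $g_\delta=\big(g-|\log\delta|/(8T)\big)_+$. For $x\in E$ let
\[
e(x)=\int_0^T|\partial_tY-b(t,Y)|\de t,\qquad G(x)=\int_0^T\big[g_\delta(t,X)+g_\delta(t,Y)\big]\de t .
\]
Then $\|e\|_{L^1(E)}\le C\delta$ and $\|G\|_{L^p(E)}\le C\|g_\delta\|_{L^1_tL^p_x}$. For a.e.\ $x\in E$, Gr\"onwall's inequality gives
\[
\sup_t|Y(t,x)-X(t,x)|\le e(x)\,\delta^{-1/4}\exp G(x).
\]
We use this bound where $G\le|\log\delta|/4$. On the rest of $E$ we use $|Y-X|\le C$ and Chebyshev's inequality. The result is
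\[
\int_E\sup_t|Y-X|\de x\le C\sqrt\delta+\frac{C\,\|g_\delta\|^p_{L^1_tL^p_x}}{|\log\delta|^p}.
\]
Together with \eqref{eq:reduce} and $g_\delta\le g$, this proves both estimates. The last assertion follows because $\|g_\delta\|_{L^1_tL^p_x}\to0$ as $\delta\to0$, by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:bv}, assuming Theorem \ref{t:stab}]
Take $Y$, $E$, $\delta$ from Lemma \ref{l:scheme}. Fix a time $\bar t$ and a coordinate vector $e_k$, and let $\zeta=\mathbf 1_E\operatorname{sign}\big((Y-X)(\bar t,\cdot)\cdot e_k\big)$. Define
\[
\rho(t)=Y(t,\cdot)_\#(\zeta\Le)-X(t,\cdot)_\#(\zeta\Le),\qquad
F(t)=Y(t,\cdot)_\#\big(\zeta\,[b(t,Y)-\partial_tY]\,\Le\big).
\]
These measures have densities bounded by $C$, and $\rho$ is weakly-$*$ continuous in time. Differentiating test functions along $Y$ and $X$ gives $\partial_t\rho+\dive(b\rho)=\dive F$. Moreover $\rho(0)=0$, $\|\rho(t)\|_{L^1}\le2|\Omega|$ and $\|F\|_{L^1_tL^1_x}\le C\delta$. Theorem \ref{t:stab}, applied to $\rho/C$, gives $\|\rho(\bar t)\|_*\le C|\log\delta|^{-1/18}$.

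The support of $\rho(\bar t)$ lies in a fixed ball. Testing with a truncation of the function $x_k$, we find
\[
\int_E|(Y-X)(\bar t,x)\cdot e_k|\de x=\int x_k\,\rho(\bar t,x)\de x\le\frac{C}{|\log\delta|^{1/18}} .
\]
We sum over $k$ and use \eqref{eq:reduce}.
\end{proof}

\section{Logarithmic stability for velocity fields with bounded variation}\label{s:bv}

In this section we prove Theorem \ref{t:stab}. As in \cite{Am}, we regularize with a kernel adapted to an approximation $M$ of $\nabla b/|\nabla b|$. Letting the kernel vary from point to point creates an error, which involves the derivative of $M$ along the flow. A bound for this derivative through the Lipschitz constant of $M$ would be far too large. We avoid this by asking $M$ to approximate $\nabla b/|\nabla b|$ only against test functions that themselves vary little along the flow. The commutator supplies test functions of exactly this kind.

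Throughout the section, constants, including those implied by $\lesssim$ and $O(\cdot)$, depend only on $d$. For functions of $(t,x)$, unmarked integrals and the norms $\|\cdot\|_1$, $\|\cdot\|_\infty$ refer to $Q=(0,T)\times\R^d$. For kernels they refer to $\R^d$, and $\hat k(\xi)=\int k(z)e^{-i\xi\cdot z}\de z$. A function on $Q$ is \emph{admissible} if it is bounded and Lipschitz in $(t,x)$. We write $P_\Sigma$ for convolution with the centered Gaussian of covariance matrix $\Sigma$. For $\sigma>0$ we set $P_\sigma=P_{\sigma I}$ and call its kernel $\gamma_\sigma$. On the torus the proof is the same, with $Q=(0,T)\times\T^d$ and with kernels on $\R^d$ acting on periodic functions.

We first replace $b$ by $P_{\delta^2}b$ and $F$ by $F+(P_{\delta^2}b-b)\rho$. The equation still holds, $F$ is still bounded, and $\|F\|_1\lesssim\delta A$. We may thus assume that all space derivatives of $b$ are bounded and integrable on $Q$. Set
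\[
\mu=|\nabla b|,\qquad D=\partial_t+b\cdot\nabla ,
\]
so that $\int\mu\le A$ and $D\rho=\dive F$.

\subsection{Three facts about convolutions}
Let $k$ be a Schwartz kernel and let $g$ be bounded. Since $\dive b=0$,
\[
D(k*g)=k*Dg+[D,k]g,\qquad[D,k]g(x)=\int_{\R^d}\nabla k(z)\cdot\big(b(x)-b(x-z)\big)g(x-z)\de z .
\]
Using $|b(x)-b(x-z)|\le|z|\int_0^1\mu(x-sz)\de s$, we get for every admissible $a\ge0$
\begin{equation}\label{eq:comm}
\int a\,\big|[D,k]g\big|\le\|g\|_\infty\Big(\big\||z|\nabla k\big\|_1\int a\mu+A\,\big\||z|^2\nabla k\big\|_1\|\nabla a\|_\infty\Big).
\end{equation}

The second fact is the identity of Ambrosio and Trevisan \cite{AT}, for a general covariance.

\begin{lem}\label{l:AT}
Let $u$ be admissible with $Du=0$, let $\psi\in L^1\cap L^\infty(Q)$, and let $\Sigma$ be a constant positive definite matrix. Then
\[
\int\psi\,DP_\Sigma u=\int_0^1\!\!\int\nabla P_{(1-s)\Sigma}\psi\cdot\sym(\nabla b\,\Sigma)\,\nabla P_{s\Sigma}u\de s .
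\]
\end{lem}

\begin{proof}
Let $\mathcal A=\frac12\Sigma:\nabla^2$. Since $\dive b=0$, every smooth $g$ satisfies
\[
\mathcal A(b\cdot\nabla g)-b\cdot\nabla\mathcal Ag=\sum_{i,j,k}\Sigma_{jk}\Big(\tfrac12\partial_{jk}b_i\,\partial_ig+\partial_jb_i\,\partial_{ik}g\Big)=\dive\big(\sym(\nabla b\,\Sigma)\nabla g\big).
\]
As $DP_\Sigma u=b\cdot\nabla P_\Sigma u-P_\Sigma(b\cdot\nabla u)$, it follows that
\[
DP_\Sigma u=\int_0^1\frac{\mathrm d}{\mathrm ds}P_{(1-s)\Sigma}(b\cdot\nabla P_{s\Sigma}u)\de s
=-\int_0^1P_{(1-s)\Sigma}\dive\big(\sym(\nabla b\,\Sigma)\nabla P_{s\Sigma}u\big)\de s .
\]
We multiply by $\psi$ and integrate by parts.
\end{proof}

The third fact is Plancherel's theorem with a slowly varying weight.

\begin{lem}\label{l:planch}
Let $|g|\le1$, and let $w\ge0$ with $w,\nabla w\in L^1(Q)$. Let $k$ be a random Schwartz kernel, possibly vector valued, while $g$ and $w$ are deterministic. Then
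\[
\E\int w\,|k*g|^2\le2\|w\|_1\sup_\xi\E|\hat k(\xi)|^2+2\|\nabla w\|_1\,\E\Big[\|k\|_1\big\||z|k\big\|_1\Big].
\]
\end{lem}

\begin{proof}
By Plancherel's theorem, $\E\int|k*(\sqrt w\,g)|^2\le\|w\|_1\sup_\xi\E|\hat k(\xi)|^2$. By the Cauchy--Schwarz inequality and $|\sqrt y-\sqrt{y'}|^2\le|y-y'|$,
\[
\big|\sqrt w\,(k*g)-k*(\sqrt w\,g)\big|^2(x)\le\|k\|_1\int_{\R^d}|k(z)|\,|w(x)-w(x-z)|\de z .
\]
The integral of the right-hand side over $Q$ is at most $\|k\|_1\||z|k\|_1\|\nabla w\|_1$.
\end{proof}

\subsection{A weak regularity lemma for the gradient}
Let $\Bb$ be the convex set of trace-free matrices of norm at most $1$. The essential point in the next lemma is that the bound on $\|DM\|_1$ does not involve the very small length $\ell$.

\begin{lem}\label{l:struct}
Let $\tau,q\in(0,1)$. There are a length $\ell\le1$ with $q\ell\ge(\tau^2q)^{1+\tau^{-2}}$ and an admissible $M:Q\to\Bb$ such that
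\begin{equation}\label{eq:M}
\ell\|\nabla M\|_\infty\lesssim1,\qquad\|DM\|_1+\ell\|\nabla DM\|_1\lesssim A/\tau ,
\end{equation}
and such that every admissible matrix field $\Psi$ satisfies
\begin{equation}\label{eq:weak}
\Big|\int(\nabla b-\mu M):\Psi\Big|\lesssim\tau\Big(A\|\Psi\|_\infty+Aq\ell\|\nabla\Psi\|_\infty+\|D\Psi\|_1\Big).
\end{equation}
\end{lem}

\begin{proof}
Write $\nabla b=\mu\Pi$ with $\Pi:Q\to\Bb$, and let $\pi:\R^{d\times d}\to\Bb$ be the nearest point projection. Set
\[
\ell_j=(\tau^2q)^j,\qquad\|\Psi\|_{(j)}=\|\Psi\|_\infty+\ell_j\|\nabla\Psi\|_\infty+A^{-1}\|D\Psi\|_1 .
\]
Start from $M^0=0$. Given $M^j$, suppose that there is an admissible $\Psi$ with
\[
\|\Psi\|_{(j+1)}\le1,\qquad\int\mu\,(\Pi-M^j):\Psi>\tau A .
\]
In that case we set $M^{j+1}=\pi(M^j+\tau\Psi)$. Otherwise we stop. Since $\pi$ is $1$-Lipschitz and fixes $\Pi$, each step gives
\[
\int\mu|\Pi-M^{j+1}|^2\le\int\mu|\Pi-M^j-\tau\Psi|^2\le\int\mu|\Pi-M^j|^2-\tau^2A .
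\]
This energy is nonnegative and initially at most $A$, so we stop at some $j\le\tau^{-2}$. Put $\ell=\tau^2\ell_j$. Then $q\ell=\ell_{j+1}\ge(\tau^2q)^{1+\tau^{-2}}$, and by homogeneity \eqref{eq:weak} holds for $M^j$.

Composition with $\pi$ does not increase the norm of any directional derivative. Summing over the steps therefore gives
\[
\|DM^j\|_1\le j\tau A\le A/\tau,\qquad\|\nabla M^j\|_\infty\le j\tau/\ell_j\le\tau/\ell .
\]
Finally let $k=\gamma_{\ell^2}$ and $M=k*M^j$. Then $M$ takes values in $\Bb$, $\ell\|\nabla M\|_\infty\le1$ and $\|M-M^j\|_\infty\lesssim\tau$. So \eqref{eq:weak} holds for $M$. We also have
\[
DM=k*DM^j+[D,k]M^j,\qquad\partial_mDM=\partial_mk*DM^j+[D,\partial_mk]M^j+\partial_mb\cdot\nabla M .
\]
The second bound in \eqref{eq:M} now follows from \eqref{eq:comm} with $a=1$.
\end{proof}

\subsection{Proof of the stability estimate}

\begin{proof}[Proof of Theorem \ref{t:stab}]
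Since the constant does not depend on $T$, it suffices to estimate $\|\rho(T)\|_*$. This is at most $A$, so we may assume that $\delta$ is small. Define $\lambda$ by
\[
\delta=\exp(-10\lambda^{-18}).
\]
We fix $f$ with $|f|\le1$ and $\Lip f\le1$, and we must show that $\int_{\R^d}\rho(T)f\de x\lesssim\lambda A$.

We write $\Rem$ for any quantity bounded in absolute value by $CA\lambda^{-C}e^{-c/\lambda}$, where $c,C>0$ depend only on $d$. A sum of $O(\lambda^{-C})$ such terms is again of this form, and $|\Rem|\lesssim\lambda A$.

\step{1}{The scales.}
Put $L=\lambda^{-10}$, and apply Lemma \ref{l:struct} with $\tau=\lambda^4$ and $q=e^{-4L}$. Then
\[
q\ell\ge e^{-5L(1+\lambda^{-8})}\ge\delta .
\]
We shall average over scales. Let $y_1$ and $y_2$ be independent and uniformly distributed in $[L,2L]$ and $[1/\lambda,2/\lambda]$ respectively, and set
\[
R=\ell e^{-y_1},\qquad r=Re^{-y_2},\qquad r_0=Re^{-3/\lambda}.
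\]
Then
\begin{equation}\label{eq:scales}
\frac{q\ell}{r_0},\ \ \frac{r_0}r,\ \ \frac rR,\ \ \frac R\ell\ \le\ e^{-1/\lambda}.
\end{equation}
Every term denoted by $\Rem$ below is small because of \eqref{eq:scales}, $\delta\le q\ell$ and $\ell\le1$. For every function $\psi\ge0$,
\begin{equation}\label{eq:law}
\E\,\psi(r)\le\frac1L\int_0^\infty\psi(r')\frac{\mathrm dr'}{r'},\qquad\E[\psi(r)\mid R]\le\lambda\int_0^\infty\psi(r')\frac{\mathrm dr'}{r'} .
\end{equation}

\step{2}{A partition of unity and the shape of the kernels.}
Choose $O(\lambda^{-C})$ smooth functions $\chi_n\ge0$ on the trace-free matrices, with sum $1$ on $\Bb$. We take them supported in balls of radius $\lambda^4$ with centers $M_n\in\Bb$ and bounded overlap, and such that $|\nabla^m\chi_n|\lesssim\lambda^{-4m}$ for $m=1,2$. Define the deterministic quantities
\[
a_n=\chi_n(M),\qquad w_n=|Da_n|,\qquad A_n=\int a_n\mu .
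\]
Then $\sum_na_n=1$ and $\sum_nA_n\le A$. By \eqref{eq:M},
\begin{equation}\label{eq:a}
\sum_n\|w_n\|_1\lesssim\lambda^{-8}A,\qquad\ell\|\nabla a_n\|_\infty\lesssim\lambda^{-4},\qquad\ell\|\nabla w_n\|_1\lesssim\lambda^{-12}A .
\end{equation}

We call $n$ a \emph{shear index} if the second largest singular value of $M_n$ is at most $\lambda^2$, and an \emph{elliptic index} otherwise. For an elliptic index we put $G_n=I$.

For a shear index, $M_n=e\otimes\nu+O(\lambda^2)$ with $|e|=1$ and $|\nu|\le1$. Since $\tr M_n=0$ we have $e\cdot\nu=O(\lambda^2)$, so we may assume that $\nu\perp e$. We put $G_n=\lambda I+(1-\lambda)e\otimes e$. Then $G_n^{-1}(e\otimes\nu)G_n=\lambda\,e\otimes\nu$, and hence
\begin{equation}\label{eq:shear}
|G_n^{-1}M_nG_n|\lesssim\lambda\qquad\text{for every shear index }n .
\end{equation}
In both cases $G_n$ is symmetric and $\lambda I\le G_n\le I$.

\step{3}{Duality.}
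Let $u$ be the admissible solution of $Du=0$ with $u(T)=f$, so that $|u|\le1$. We test the equation for $\rho$ with the admissible function
\[
\bar u=\E\sum_na_nP_{r^2G_n^2}u .
\]
This is allowed because $\rho$, $b\rho$ and $F$ are integrable, and it gives
\[
\int_{\R^d}\rho(T)\bar u(T)\de x-\int_{\R^d}\rho(0)\bar u(0)\de x=\int\rho\,D\bar u-\int F\cdot\nabla\bar u .
\]
We have $|\bar u|\le1$, $\|\nabla\bar u\|_\infty\lesssim\lambda^{-C}\E[1/r]$ and $|\bar u(T)-f|\lesssim\E\,r$. Therefore
\[
\int_{\R^d}\rho(T)f\de x=\int\rho\,D\bar u+\Rem .
\]
Let $k_n$ be the kernel of the operator $\E(P_{r^2G_n^2}-P_{r^2})$. Since $\sum_nDa_n=0$,
\begin{equation}\label{eq:split}
\int\rho\,D\bar u=\sum_n\int\rho\,(Da_n)\,(k_n*u)+\E\sum_n\int a_n\rho\,DP_{r^2G_n^2}u .
\end{equation}
By \eqref{eq:law} and Frullani's integral, for $\xi\ne0$,
\[
0\le\hat k_n(\xi)\le\frac1L\int_0^\infty\big(e^{-r^2|G_n\xi|^2/2}-e^{-r^2|\xi|^2/2}\big)\frac{\mathrm dr}r=\frac1L\log\frac{|\xi|}{|G_n\xi|}\le\frac{|\log\lambda|}L .
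\]
Also $\|k_n\|_1\le2$ and $\||z|k_n\|_1\lesssim\E\,r$. By the Cauchy--Schwarz inequality, Lemma \ref{l:planch} and \eqref{eq:a}, the first sum in \eqref{eq:split} is bounded by
\[
\sum_n\|w_n\|_1^{1/2}\Big(\int w_n|k_n*u|^2\Big)^{1/2}\lesssim\frac{|\log\lambda|}L\sum_n\|w_n\|_1+\Rem\lesssim\lambda A .
\]

\step{4}{The commutator as a test function for $\nabla b$.}
We turn to the second sum in \eqref{eq:split}. For $s\in(0,1)$, let $K_{n,s}$ be the vector valued kernel of $r\sqrt s\,G_n\nabla P_{sr^2G_n^2}$. Explicitly,
\[
K_{n,s}(z)=(\det\Gamma)^{-1}(\nabla\gamma_1)(\Gamma^{-1}z),\qquad\Gamma=r\sqrt s\,G_n .
\]
For $m=0,1,2$ we thus have
\begin{equation}\label{eq:K}
\big\||z|^mK_{n,s}\big\|_1\lesssim r^m,\qquad\big\||z|^m\nabla K_{n,s}\big\|_1\lesssim|G_n^{-1}|\,(r\sqrt s)^{m-1}.
\end{equation}
Since $|\hat K_{n,s}(\xi)|=|\Gamma\xi|e^{-|\Gamma\xi|^2/2}$, we also have
\begin{equation}\label{eq:Khat}
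\int_0^\infty|\hat K_{n,s}(\xi)|^2\frac{\mathrm dr}r\le\frac12\qquad\text{for all }\xi .
\end{equation}
Define the admissible fields
\[
U_n=K_{n,s}*u,\qquad V_n=K_{n,1-s}*\rho,\qquad Z_n=\sym(V_n\otimes U_n).
\]
They are bounded by a dimensional constant. We apply Lemma \ref{l:AT} with $\psi=a_n\rho$ and $\Sigma=r^2G_n^2$. Note that $G_n^{-1}\sym(\nabla b\,G_n^2)G_n^{-1}=\sym(G_n^{-1}\nabla b\,G_n)$, and that $K_{n,1-s}*(a_n\rho)=a_nV_n+O(r\|\nabla a_n\|_\infty)$. We obtain
\[
\sum_n\int a_n\rho\,DP_{r^2G_n^2}u=\int_0^1\frac{J(s)\de s}{\sqrt{s(1-s)}}+\Rem,\qquad J(s)=\sum_n\int a_n\nabla b:(G_n^{-1}Z_nG_n).
\]
Since $|J(s)|\lesssim A/\lambda$, the values of $s$ within $\lambda^4$ of $0$ or $1$ contribute $O(\lambda A)$. It remains to prove that
\begin{equation}\label{eq:goal}
\E|J(s)|\lesssim\lambda A\qquad\text{for }\lambda^4\le s\le1-\lambda^4 .
\end{equation}

Fix such an $s$. We have $DU_n=[D,K_{n,s}]u$ and $DV_n=[D,K_{n,1-s}]\rho+K_{n,1-s}*\dive F$. The last term has $L^1$ norm $O(\lambda^{-3}\delta A/r)=\Rem$. So \eqref{eq:comm} and \eqref{eq:K} give
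\begin{equation}\label{eq:Z}
|Z_n|\lesssim1,\quad|\nabla Z_n|\lesssim\frac{\lambda^{-3}}r,\quad\|DZ_n\|_1\lesssim\frac A\lambda,\quad\int a_n|DZ_n|\lesssim|G_n^{-1}|A_n+\Rem .
\end{equation}
Moreover $Z_n$ is small on average, in the following two senses:
\begin{equation}\label{eq:Zsmall}
\E\int w_n|Z_n|\lesssim\frac{\|w_n\|_1}L+\Rem,\qquad\E\int P_{R^2}(a_n\mu)\,|Z_n|\lesssim\lambda A_n+\Rem .
\end{equation}
Both bounds follow from $|Z_n|\le|U_n|^2+|V_n|^2$, Lemma \ref{l:planch}, \eqref{eq:law} and \eqref{eq:Khat}. For the first we use the weight $w_n$ and \eqref{eq:a}. For the second we condition on $R$ and use the weight $w=P_{R^2}(a_n\mu)$, which satisfies $\|w\|_1=A_n$ and $\|\nabla w\|_1\lesssim A_n/R$.

\step{5}{Making the test function almost orthogonal to $M_n$.}
We claim that for every $n$ there is an admissible matrix field $\Psi_n$, depending on $r$ and $R$, such that
\begin{gather}
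\int a_n\nabla b:(G_n^{-1}Z_nG_n)=\int a_n\nabla b:\Psi_n+\Rem,\label{eq:P1}\\
|\Psi_n|\lesssim\lambda^{-3},\qquad|\nabla\Psi_n|\lesssim\lambda^{-6}/r,\label{eq:P2}\\
\int a_n|D\Psi_n|\lesssim\lambda^{-3}A_n+\Rem,\qquad\int w_n|\Psi_n|\lesssim\lambda^{-3}\int w_n|Z_n|+\Rem,\label{eq:P3}\\
\E\int a_n\mu\,|M_n:\Psi_n|\lesssim\lambda A_n+\Rem.\label{eq:P4}
\end{gather}
For a shear index we take $\Psi_n=G_n^{-1}Z_nG_n$. Then \eqref{eq:P1} is trivial, and \eqref{eq:P2} and \eqref{eq:P3} follow from \eqref{eq:Z}. Since $M_n:\Psi_n=(G_n^{-1}M_nG_n):Z_n$, \eqref{eq:P4} follows from \eqref{eq:shear}.

Now let $n$ be an elliptic index, so that $G_n=I$. We subtract from $Z_n$ a matrix field with divergence-free rows. Let $M_n=\sum_i\sigma_i\,\zeta_i\otimes\nu_i$ be a singular value decomposition, with $\sigma_1\ge\sigma_2>\lambda^2$. Put
\[
W=\sigma_1^{-1}\zeta_1\otimes\nu_1+\sigma_2^{-1}\zeta_2\otimes\nu_2,\qquad H=(M_n:W)I-M_n^TW=2I-\nu_1\otimes\nu_1-\nu_2\otimes\nu_2 .
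\]
Then $|W|\lesssim\lambda^{-2}$, and $H$ is symmetric with $H\ge I$. The vector valued kernel
\[
k=-\frac12\int_{r_0^2}^{R^2}\nabla\gamma_\sigma\de\sigma
\]
satisfies $\dive k=\gamma_{r_0^2}-\gamma_{R^2}$. By scaling, and because $\log(R/r_0)=3/\lambda$,
\begin{equation}\label{eq:k}
\|\nabla k\|_1+\big\||z|\nabla^2k\big\|_1\lesssim\lambda^{-1},\qquad\|k\|_1+\big\||z|\nabla k\big\|_1+\big\||z|^2\nabla^2k\big\|_1\lesssim R .
\end{equation}
Define
\[
g=M_n:Z_n,\qquad\omega=H^{-1}(k*g),\qquad\Xi_{ijm}=W_{ij}\omega_m-W_{im}\omega_j,\qquad\Theta_{ij}=\sum_m\partial_m\Xi_{ijm},
\]
and let $\Psi_n=Z_n-\Theta$. We check the four properties in turn.

Since $\Xi_{ijm}$ is antisymmetric in $(j,m)$, we have $\sum_{j,m}\partial_{jm}b_i\,\Xi_{ijm}=0$. An integration by parts gives
\[
\Big|\int a_n\nabla b:\Theta\Big|=\Big|\sum_{i,j,m}\int\partial_ma_n\,\partial_jb_i\,\Xi_{ijm}\Big|\lesssim\lambda^{-2}RA\|\nabla a_n\|_\infty=\Rem ,
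\]
which is \eqref{eq:P1}.

The entries of $\Theta$ are linear combinations of the entries of $\nabla k*g$, with constant coefficients of size $O(\lambda^{-2})$. So \eqref{eq:P2} follows from \eqref{eq:Z} and \eqref{eq:k}. The same bounds, together with \eqref{eq:comm} and \eqref{eq:a}, give
\begin{align*}
\int a_n|\nabla k*Dg|&\le\|\nabla k\|_1\int a_n|Dg|+\big\||z|\nabla k\big\|_1\|\nabla a_n\|_\infty\|Dg\|_1\lesssim\lambda^{-1}A_n+\Rem,\\
\int a_n\big|[D,\nabla k]g\big|&\lesssim\lambda^{-1}A_n+RA\|\nabla a_n\|_\infty=\lambda^{-1}A_n+\Rem,\\
\int w_n|\nabla k*g|&\le\|\nabla k\|_1\int w_n|g|+\big\||z|\nabla k\big\|_1\|\nabla w_n\|_1\|g\|_\infty\lesssim\lambda^{-1}\int w_n|Z_n|+\Rem .
\end{align*}
These three estimates imply \eqref{eq:P3}.

Finally, by the definition of $H$,
\[
M_n:\Theta=(M_n:W)\dive\omega-\sum_{j,m}(M_n^TW)_{jm}\partial_m\omega_j=\dive(H\omega)=P_{r_0^2}g-P_{R^2}g .
\]
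Hence
\[
|M_n:\Psi_n|\le|g-P_{r_0^2}g|+|P_{R^2}g|\le C\lambda^{-3}r_0/r+P_{R^2}|Z_n| .
\]
We multiply by $a_n\mu$, integrate, and use the second bound in \eqref{eq:Zsmall}. This proves \eqref{eq:P4} and the claim.

\step{6}{Conclusion.}
Let $\Psi=\sum_na_n\Psi_n$. By \eqref{eq:P1},
\[
J(s)=\int(\nabla b-\mu M):\Psi+\sum_n\int a_n\mu\,(M-M_n):\Psi_n+\sum_n\int a_n\mu\,M_n:\Psi_n+\Rem .
\]
On the support of $a_n$ we have $|M-M_n|\le\lambda^4$, so the second term is $O(\lambda A)$ by \eqref{eq:P2}. By \eqref{eq:P4}, the absolute value of the third term has expectation $O(\lambda A)$.

For the first term we use \eqref{eq:weak}. By \eqref{eq:P2} and \eqref{eq:a} we have $\|\Psi\|_\infty\lesssim\lambda^{-3}$ and $Aq\ell\|\nabla\Psi\|_\infty=\Rem$. By \eqref{eq:P3}, \eqref{eq:Zsmall} and \eqref{eq:a},
\[
\E\|D\Psi\|_1\le\E\sum_n\int\big(a_n|D\Psi_n|+w_n|\Psi_n|\big)\lesssim\lambda^{-3}\Big(A+\frac{\lambda^{-8}A}L\Big)+\Rem\lesssim\lambda^{-3}A .
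\]
Since $\tau=\lambda^4$, it follows that $\E\big|\int(\nabla b-\mu M):\Psi\big|\lesssim\lambda A$. This proves \eqref{eq:goal} and the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:mix}]
Let $\zeta=1$ on $X(T,S)$ and $\zeta=-1$ elsewhere. Let $\zeta_r(x)$ be the average of $\zeta$ over $x+B_r$, so that $|\zeta_r|\le1-2\kappa$. Let $\rho$ be the function transported by $b$ with final value $\rho(T)=(\zeta-\zeta_r)/2$. Then $|\rho|\le1$ and $\|\rho(T)\|_*\le r$. On the other hand, $\rho(0)\ge\kappa$ on $S$ and $\rho(0)\le-\kappa$ off $S$. Testing with the signed distance to $\partial S$ gives $\|\rho(0)\|_*\ge\kappa/8$. Theorem \ref{t:stab}, applied backward in time with $\delta=r$ and $F=0$, gives $\kappa/8\le C_dA|\log r|^{-1/18}$.
\end{proof}

\section{Optimality of the rate for Sobolev velocity fields}

To prove Theorem \ref{t:opt}, we hide a displacement of order $h^2$ inside the first time step. A sequence of about $|\log h|$ shears then amplifies it to order one, for initial points in a ball of volume about $|\log h|^{-p}$. The shears have random phases, and we need the following estimate.

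\begin{lem}\label{l:moment}
Let $\omega$ be uniformly distributed in $[0,2\pi]$. There is an absolute constant $C_*$ such that, for all $a>0$ and $y\in\R$,
\[
\E\,|\sin(y+a\cos\omega)|^{-1/4}\le C_*(1+a^{-1/4}).
\]
\end{lem}

\begin{proof}
For $0<t<1$, the set of $z\in[-1,1]$ with $|\sin(y+az)|\le t$ consists of at most $C(1+a)$ intervals of length at most $\pi t/a$. The variable $\cos\omega$ has density $\pi^{-1}(1-z^2)^{-1/2}$, so it falls in a set of length $m$ with probability at most $C\sqrt m$. Hence $|\sin(y+a\cos\omega)|\le t$ has probability at most $\sqrt{Bt}$ for all $t>0$, where $B=C(1+1/a)\geq 1$. The expectation is therefore at most $\int_0^\infty\min\{1,\sqrt B\,s^{-2}\}\de s=2B^{1/4}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:opt}]
Fix $K\ge8$ such that $C_*(K/2)^{-1/4}\le1/2$. Let $n=\lceil\log_2N\rceil$ and put
\[
\varrho=\frac{n^{-p/d}}8,\qquad\ell_k=\frac{2^{k-n}}{16K},\qquad R_k=\varrho+2K\ell_k .
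\]
Note that $R_k\le1/4$ for $k\le n$. Let $(i_k,j_k)=(1,2)$ for odd $k$, and $(i_k,j_k)=(2,1)$ for even $k$.

\step{1}{The shears.}
For $1\le k\le n$ and a phase $\omega_k$, consider the shear
\[
K\ell_k\sin(x_{j_k}/\ell_k+\omega_k)\,e_{i_k}.
\]
It has the form $(-\partial_2\psi,\partial_1\psi,0,\dots,0)$ with $\psi=\pm K\ell_k^2\cos(x_{j_k}/\ell_k+\omega_k)$. We multiply $\psi$ by $\chi(x/R_k)$, where $\chi\in C_c^\infty(B_2)$ equals $1$ on $B_1$. This gives a smooth divergence-free field $w_k$, supported in $B_{2R_k}$ and equal to the shear on $B_{R_k}$. Since $\ell_k\le R_k$,
\[
\|w_k\|_{L^\infty}\le C\ell_k,\qquad\|\nabla w_k\|_{L^p}\le CR_k^{d/p}\le C\big(n^{-1}+\ell_k^{d/p}\big).
\]
The numbers $\tau_k=n^{-1}+\ell_k+\ell_k^{d/p}$, $1\le k\le n$, have sum at most $C$. So we can divide $[1/2,1]$ into consecutive intervals $I_1,\dots,I_n$ with $|I_k|\ge c\tau_k$. For $t\in I_k$ we set
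\[
b^0(t,x)=b^1(t,x)=\phi_k(t)w_k(x),
\]
where $\phi_k$ is smooth, has compact support in the interior of $I_k$, has integral $1$, and satisfies $0\le\phi_k\le2/|I_k|$. These fields obey the required bounds for every choice of the phases.

Since $\sum_{m\le k}K\ell_m<2K\ell_k$, a particle that is in $B_\varrho$ at time $1/2$ stays in $B_{R_k}$ during $I_k$. It is therefore moved by the exact shears.

\step{2}{The hidden displacement.}
Let $b^0=0$ for $t\le1/2$, and let $b^1=0$ for $h\le t\le1/2$. Fix smooth divergence-free fields $z_1$ and $z_2$, compactly supported in $B_1$ and equal to $e_1$ and $x_1e_2$ on $B_{1/2}$. On the four quarters of $[0,h]$, let $b^1$ be $z_1$, $z_2$, $-z_1$, $-z_2$ in this order, each multiplied by a smooth function of time. We take these functions with values in $[0,2]$, with integral $h/4$, and compactly supported inside their quarters.

The fields $b^0$ and $b^1$ then have the same values at the grid times and the same integrals over the steps. For $x\in B_{\varrho/2}$ and small $h$, composing the four flows gives
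\[
X^0(1/2,x)=x,\qquad X^1(1/2,x)=x+\frac{h^2}{16}e_2 .
\]
Both points lie in $B_\varrho$.

\step{3}{Amplification.}
Let the phases be independent and uniform in $[0,2\pi]$, and fix $x\in B_{\varrho/2}$. Let $\Delta_k$ be the value of $X^1-X^0$ at the start of $I_k$, and let $\Delta_{n+1}$ be its value at time $1$. Put
\[
\xi_k=\Big|\sin\frac{\Delta_k\cdot e_{j_k}}{2\ell_k}\Big| .
\]
For $k=1$ the argument of the sine lies in $[Kh/4,Kh/2]$, so $\xi_1\ge h\ge2^{-n}$ for small $h$. The formula for a difference of sines gives
\[
\Delta_{k+1}\cdot e_{i_k}=\Delta_k\cdot e_{i_k}+2K\ell_k\,\xi_k\cos(\omega_k+y_k),
\]
where $y_k$ depends only on $x$ and on $\omega_1,\dots,\omega_{k-1}$. Recall that $j_{k+1}=i_k$ and $\ell_{k+1}=2\ell_k$. We condition on the earlier phases and apply Lemma \ref{l:moment} with $a=K\xi_k/2$. This gives
\[
\E\,\xi_{k+1}^{-1/4}\le C_*+\tfrac12\,\E\,\xi_k^{-1/4}.
\]
Hence $\E\,\xi_{n+1}^{-1/4}\le2C_*+1$, and Jensen's inequality gives $\E\,\xi_{n+1}\ge(2C_*+1)^{-4}$. Since $|\Delta_{n+1}|\ge2\ell_{n+1}\xi_{n+1}=\xi_{n+1}/(4K)$, we obtain
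\[
\E\int_{B_{\varrho/2}}|X^1(1,x)-X^0(1,x)|\de x\ge\frac{|B_{\varrho/2}|}{4K(2C_*+1)^4}\ge\frac{2c}{|\log h|^p}.
\]
Some choice of the phases satisfies this inequality without the expectation. Under (R2) the two fields have the same numerical flow, because convolution in space commutes with integration in time. The triangle inequality completes the proof of (i).

\step{4}{A single velocity field.}
Choose disjoint balls $x_j+B_{2s_j}\subset B_1$, $j\ge1$. Then choose steps $h_j\to0$ so small that (i) applies and
\[
j\,\eta(h_j)\le s_j^{d+1},\qquad\e(h_j)<s_j/4 .
\]
Let $b^0_j$ and $b^1_j$ be the fields given by (i) for $h=h_j$. For indices $\sigma_j\in\{0,1\}$ to be chosen, define
\[
b(t,x)=\sum_js_j\,b_j^{\sigma_j}\Big(t,\frac{x-x_j}{s_j}\Big).
\]
The summands have disjoint supports and $\sum_js_j^d\le1$. Thus $b$ is divergence-free and bounded, and belongs to $L^\infty_tW^{1,p}_x$, with bounds independent of the $\sigma_j$. On $x_j+B_{s_j}$ its regular Lagrangian flow is the rescaled flow of $b_j^{\sigma_j}$.

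Consider the scheme with step $h_j$, for $j$ so large that (R2) holds. The mollified field vanishes on the boundary of the ball $x_j+B_{3s_j/2}$. Each step of the scheme is a homeomorphism of $\R^d$ that fixes this sphere pointwise, so it maps the ball to itself. The numerical flow in the ball therefore depends only on the integrals of the $j$-th summand over the steps, and hence on none of the indices $\sigma_1,\sigma_2,\dots$. By (i) and scaling, we can choose $\sigma_j$ so that, for $h=h_j$,
\[
\Err\ge\frac{c\,s_j^{d+1}}{|\log h_j|^p}\ge\frac{c\,j\,\eta(h_j)}{|\log h_j|^p}.
\]
This proves (ii).
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACM} G. Alberti, G. Crippa, A. L. Mazzucato, \emph{Exponential self-similar mixing by incompressible flows}, J. Amer. Math. Soc. \textbf{32} (2019).

\bibitem{Am} L. Ambrosio, \emph{Transport equation and Cauchy problem for $BV$ vector fields}, Invent. Math. \textbf{158} (2004).

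\bibitem{AT} L. Ambrosio, D. Trevisan, \emph{Well-posedness of Lagrangian flows and continuity equations in metric measure spaces}, Anal. PDE \textbf{7} (2014).

\bibitem{BCG} A. Blumenthal, M. Coti Zelati, R. S. Gvalani, \emph{Exponential mixing for random dynamical systems and an example of Pierrehumbert}, Ann. Probab. \textbf{51} (2023).

\bibitem{BRC} A. Bou-Rabee, W. Cooperman, \emph{Superexponential mixing with shears and rotations}, arXiv:2612.03858.

\bibitem{Bo} F. Bouchut, \emph{Renormalized solutions to the Vlasov equation with coefficients of bounded variation}, Arch. Ration. Mech. Anal. \textbf{157} (2001).

\bibitem{BC} F. Bouchut, G. Crippa, \emph{Lagrangian flows for vector fields with gradient given by a singular integral}, J. Hyperbolic Differ. Equ. \textbf{10} (2013).

\bibitem{Br} A. Bressan, \emph{A lemma and a conjecture on the cost of rearrangements}, Rend. Sem. Mat. Univ. Padova \textbf{110} (2003).

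\bibitem{BCDJ} E. Bru\`e, M. Colombo, G. De Philippis, C. J. P. Johansson, \emph{Regularity estimates in transport equations via heat flow and quantitative differentiation}, arXiv:2607.13751.

\bibitem{BN} E. Bru\`e, Q.-H. Nguyen, \emph{Sharp regularity estimates for solutions of the continuity equation drifted by Sobolev vector fields}, Anal. PDE \textbf{14} (2021).

\bibitem{CCCDS} G. Ciampa, T. Cortopassi, G. Crippa, R. D'Ambrosio, S. Spirito, \emph{A priori error estimates for the $\theta$-method for the flow of nonsmooth velocity fields}, arXiv:2506.02747.

\bibitem{Co} T. Cortopassi, \emph{An explicit Euler method for Sobolev vector fields with applications to the continuity equation on non cartesian grids}, arXiv:2402.04118.

\bibitem{CDL} G. Crippa, C. De Lellis, \emph{Estimates and regularity results for the DiPerna--Lions flow}, J. Reine Angew. Math. \textbf{616} (2008).

\bibitem{DR} G. De Philippis, F. Rindler, \emph{On the structure of $\mathcal A$-free measures and applications}, Ann. of Math. \textbf{184} (2016).

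\bibitem{DPL} R. J. DiPerna, P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. \textbf{98} (1989).

\bibitem{FK} A. Frieze, R. Kannan, \emph{Quick approximation to matrices and applications}, Combinatorica \textbf{19} (1999).

\bibitem{HS} L. Huysmans, A. R. Said, \emph{Mixing estimates for passive scalar transport by $BV$ vector fields}, arXiv:2504.03023.

\bibitem{Pi} R. T. Pierrehumbert, \emph{Tracer microstructure in the large-eddy dominated regime}, Chaos Solitons Fractals \textbf{4} (1994).

\bibitem{TTV} L. Trevisan, M. Tulsiani, S. Vadhan, \emph{Regularity, boosting, and efficiently simulating every high-entropy distribution}, Proc. 24th IEEE Conference on Computational Complexity (2009).

\end{thebibliography}

\end{document}
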